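\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\esssup}{ess\,sup}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\title{Zonotopes as Extremizers of H\"older-Brascamp-Lieb Inequalities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The inequality of Rogers and Brascamp-Lieb-Luttinger identifies the sets of prescribed measures which maximize a H\"older-Brascamp-Lieb form when the linear maps have rank one. We solve the same problem for any number of maps with one-dimensional kernels, in every dimension. The maximum is attained by the projections of a zonotope. Consequently, every bounded measurable set can be exchanged for a zonoid of the same volume, none of whose hyperplane projections is larger. These results come from a sharp inequality for the smallest H\"older-Brascamp-Lieb function in the sense of O'Neill. We prove that inequality for a class of maps of every rank and determine the cases of equality.
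\end{abstract}

\maketitle

\section{Introduction}

For subsets of $\R$, the Riesz-Sobolev inequality says that
\begin{equation}\label{eq:RS}
\iint 1_{E_1}(y)1_{E_2}(x-y)1_{E_3}(x)\,dxdy
\end{equation}
is largest, among sets of given measures, when the sets are intervals centered at the origin. It is the counterpart for sets of the sharp form of Young's convolution inequality, whose extremizers are Gaussians.

Young's inequality belongs to a much larger family. Let $L_j:\R^d\to\R^{d_j}$, $1\leq j\leq n$, be surjective linear maps. Their {\it H\"older-Brascamp-Lieb (HBL) polytope} $\PP$ consists of all $s\in[0,1]^n$ such that
\begin{equation}\label{eq:polytope}
\sum_js_jd_j=d,\qquad \dim W\leq\sum_js_j\dim(L_jW)\quad\text{for all subspaces }W\subset\R^d.
\end{equation}
By \cite{BCCT}, these are exactly the exponents for which $B(y)=y_1^{s_1}\cdots y_n^{s_n}$ satisfies
\begin{equation}\label{eq:HBL}
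\int_{\R^d}B(f_1(L_1x),\dots,f_n(L_nx))\,dx\leq CB\left(\int\! f_1,\dots,\int\! f_n\right)
\end{equation}
for all integrable $f_j\geq0$. For such $B$, the best constant is determined by Gaussians \cite{Lieb}, and much is now known about near-extremizers as well \cite{BC,Ammari}.

O'Neill \cite{ON} calls any $B$ satisfying \eqref{eq:HBL} an {\it HBL function}. He showed that a nondecreasing $B$ which vanishes on the coordinate hyperplanes is an HBL function if and only if $B(\lambda_1y_1,\dots,\lambda_ny_n)\geq cB_0(\lambda)B(y)$ for some $c>0$, where
\begin{equation}\label{eq:B0}
B_0(y)=\min_{s\in\PP}\;y_1^{s_1}\cdots y_n^{s_n}\qquad(0^0=1).
\end{equation}
In this sense $B_0$ is the smallest HBL function. He then studied the problem of maximizing the left side of \eqref{eq:HBL} when the masses $\int f_j$ are prescribed. For Young's maps and a class of $B$, he proved that maximizers exist and need not be Gaussian.

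For the maps considered below, $B_0$ acts on indicator functions as the product. The extremal problem for $B_0$ therefore contains the basic geometric question of the subject: {\it how large can a set be if the measures of its images under the $L_j$ are given?} Rogers \cite{Rogers} and Brascamp, Lieb and Luttinger \cite{BLL} answered this for maps of rank one, and for the same linear forms applied to vector variables. Their proofs use Steiner symmetrization, which is not available for other maps. Outside that setting, maximizers may even fail to exist \cite{CM}.

The other classical family is that of Loomis and Whitney \cite{LW}, in which $d_j=d-1$. For $n=d$ independent kernels the answer is a parallelepiped; see also the box theorem of \cite{BT}. For $n>d\geq3$, Ball \cite{Ball} bounded the volume by means of the Brascamp-Lieb inequality, but such bounds are in general not attained by sets. The problem is understood for {\it convex} bodies, where Cauchy's formula turns projections into mixed volumes and Minkowski's inequality applies \cite{Petty,Sch67}. For other sets, Cauchy's formula counts a line each time it enters the set. It overestimates the projections, so isoperimetric inequalities give no information. Sharp bounds for arbitrary compact sets are known for rotation invariant averages of projections, again by symmetrization; see \cite{MY}.

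In this paper we settle the case $d_j=d-1$ for all $n$, all $d\geq2$ and all masses. Let $v_j$ span the kernel of $L_j$, normalized by $|v_j|^2=\det(L_jL_j^T)$. We assume that the $v_j$ span $\R^d$, since $\PP$ is empty otherwise. For $w\in[0,\infty)^n$, define a {\it zonotope} and its volume by
\[
Z_w=\sum_{j}[0,w_jv_j],\qquad V(w)=|Z_w|=\sum_{j_1<\dots<j_d}|\det(v_{j_1},\dots,v_{j_d})|\,w_{j_1}\cdots w_{j_d}.
\]
A spanning family of nonzero vectors is {\it irreducible} if it is not contained in the union of two complementary proper subspaces.

\begin{theorem}\label{thm:extremizers}
Let $L_j:\R^d\to\R^{d-1}$ be as above and let $m_1,\dots,m_n>0$. There exists $w$ with $V(w)>0$ such that
\begin{equation}\label{eq:KKT}
|L_jZ_w|\leq m_j\ \text{ for all }j,\qquad |L_jZ_w|=m_j\ \text{ whenever }w_j>0.
\end{equation}
For any such $w$, the maximum of $\int B_0(f_1(L_1x),\dots,f_n(L_nx))\,dx$ over $f_j\geq0$ with $\int f_j=m_j$ is
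\begin{equation}\label{eq:value}
|Z_w|=\min_{w':V(w')>0}\left(\frac{(w'\cdot m)^d}{d^d\,V(w')}\right)^{1/(d-1)}.
\end{equation}
It is attained by the indicator functions of any sets $E_j\supset L_jZ_w$ with $|E_j|=m_j$.

Suppose also that $\{v_j:w_j>0\}$ is irreducible. Then a tuple with these masses is a maximizer if and only if, for some $Z'=x_0+rZ_w$ with $r>0$, almost everywhere $f_j=r^{1-d}1_{L_jZ'}$ when $w_j>0$, and $f_j\geq r^{1-d}1_{L_jZ'}$ when $w_j=0$.
\end{theorem}

This leads to a rearrangement principle which treats all directions at once. Given a measurable $\Omega\subset\R^d$ and a subspace $K$, let the {\it shadow} of $\Omega$ along $K$ be the set of $z\in K^\perp$ for which $\Omega\cap(z+K)$ has positive measure in $z+K$. Write $\sigma_K(\Omega)$ for its measure. The shadow is contained in the orthogonal projection of $\Omega$, and for a convex body the two have the same measure. A {\it zonoid} is a limit of zonotopes.

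\begin{theorem}\label{thm:zonoid}
For every bounded measurable $\Omega\subset\R^d$ of positive measure, there is a zonoid $Z$ such that $|Z|=|\Omega|$ and $\sigma_K(Z)\leq\sigma_K(\Omega)$ for every line $K$ through the origin.
\end{theorem}

Both theorems follow from an inequality which involves maps of every rank. Let $v_1,\dots,v_n$ now be any nonzero vectors spanning $\R^d$, and let $Z=\sum_i[0,v_i]$. For $I\subset\{1,\dots,n\}$, let $v_I$ be the matrix with columns $v_i$, $i\in I$, and put $[I]=\det(v_I^Tv_I)^{1/2}$. Let $K_I$ be the span of these columns, let $P_I$ be the orthogonal projection onto $K_I^\perp$, and write $\sigma_I=\sigma_{K_I}$. Finally, let $\I_k$ be the collection of $k$-element sets with $[I]>0$.

\begin{theorem}\label{thm:main}
Let $1\leq k\leq d-1$, and let $B_0$ be given by \eqref{eq:B0} for the maps $\{P_I\}_{I\in\I_k}$. Then for all measurable $f_I:K_I^\perp\to[0,\infty)$,
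\begin{equation}\label{eq:main}
\binom dk|Z|^{k/d}\left(\int_{\R^d}B_0\big((f_I(P_Ix))_{I\in\I_k}\big)\,dx\right)^{1-k/d}\leq\sum_{I\in\I_k}[I]\int f_I.
\end{equation}
In particular, every measurable $\Omega\subset\R^d$ satisfies
\begin{equation}\label{eq:sets}
\binom dk|Z|^{k/d}|\Omega|^{1-k/d}\leq\sum_{I\in\I_k}[I]\,\sigma_I(\Omega),
\end{equation}
with equality for $\Omega=Z$.
\end{theorem}

For convex $\Omega$, \eqref{eq:sets} is a case of the Alexandrov-Fenchel inequalities \cite{Sch}. To describe equality, let $\R^d=\bigoplus_\alpha V_\alpha$ be the finest direct sum decomposition in which each $v_i$ lies in one of the summands. Then $Z=\sum_\alpha Z_\alpha$ with $Z_\alpha\subset V_\alpha$. The family $\{v_i\}$ is irreducible exactly when there is only one summand.

\begin{theorem}\label{thm:equality}
Let $1\leq k\leq d-1$.

1) If $0<|\Omega|<\infty$, then equality holds in \eqref{eq:sets} if and only if, up to a null set, $\Omega=x_0+r\sum_\alpha\Omega_\alpha$ with $r>0$. Here $\Omega_\alpha=Z_\alpha$ if $\dim V_\alpha\geq2$, while $\Omega_\alpha$ is any measurable subset of $V_\alpha$ with the same length as $Z_\alpha$ if $\dim V_\alpha=1$.

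2) If $\{v_i\}$ is irreducible, then the two sides of \eqref{eq:main} are equal, positive and finite if and only if there are $c,r>0$ and $x_0$ such that $f_I=c1_{P_I(x_0+rZ)}$ almost everywhere for all $I$.
\end{theorem}

In the plane, the statements about sets belong to the rank one theory; see \cite{BLL,Burchard,CF}. To our knowledge they are new in dimension three and higher, apart from the cases recalled above. The inequality for $B_0$ appears to be new even for Young's maps. We do not solve the extremal problem for arbitrary maps of intermediate rank, or for arbitrary $B$.

In Section 2, we prove Theorem \ref{thm:main} by optimal transport. Several ingredients are borrowed. Gromov \cite{Gromov} parametrized Minkowski sums by sums of gradients, and Alesker, Dar and Milman \cite{ADM} combined this with Brenier's map to estimate mixed volumes. Sums of one-variable maps, and determinant inequalities like Lemma \ref{lemma:det}, are central to Barthe's proof of the Brascamp-Lieb inequality \cite{Barthe}. Serre \cite{Serre} tested Brenier's map against divergence-free tensors. What we add is a choice of target measure for which the estimate splits into terms that are monotone along entire fibers of the $P_I$. Each fiber is then counted once, however often it meets $\Omega$.

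Section 3 derives the existence of extremizers and Theorem \ref{thm:zonoid}. Section 4 treats the cases of equality and completes Theorem \ref{thm:extremizers}. Section 5 gives examples and consequences.

\section{A Sharp Inequality for the Smallest HBL Function}

We first check that $Z$ gives equality. The volume of a zonotope is $|Z|=\sum_{J\in\I_d}[J]$; see \cite[Section 5.3]{Sch}. Applied to $P_IZ$, the same formula gives
\begin{equation}\label{eq:projvol}
[I]\,|P_IZ|=\sum_{J\in\I_d,\ J\supset I}[J].
\end{equation}
Summing over $I\in\I_k$ yields $\binom dk|Z|$, as claimed.

We will use two facts of linear algebra repeatedly. Since $k<d$ and each $v_i$ extends to a basis chosen from the family,
\begin{equation}\label{eq:lines}
\bigcap_{I\in\I_k,\ I\ni i}K_I=\R v_i.
\end{equation}
Also, a linear map having every $v_i$ as an eigenvector is scalar on each $V_\alpha$. Indeed, its eigenspaces form a direct sum decomposition of which $\bigoplus V_\alpha$ is a refinement.

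The pointwise part of the proof is the following lemma.

\begin{lemma}\label{lemma:det}
Let $a_i=c_iTv_i$, where $c_i>0$ and $T$ is invertible, and suppose $\sum_ia_ia_i^T=\Id$. Put $\pi_I=\binom dk^{-1}\det(a_I^Ta_I)$ for $I\in\I_k$. Then $(\frac{d}{d-k}\pi_I)_I$ lies in $\PP$, and for all positive definite $M$ and all $y_I>0$,
\begin{equation}\label{eq:det}
\sum_{I\in\I_k}y_I\det(a_I^TMa_I)\geq\binom dk(\det M)^{k/d}\prod_{I\in\I_k}y_I^{\pi_I}.
\end{equation}
If equality holds, then $Ma_i=\mu_ia_i$ for some numbers $\mu_i$, and $y_I\prod_{i\in I}\mu_i$ is independent of $I$.
\end{lemma}

Since each $\pi_I$ is positive, the lemma shows in particular that $\PP$ is nonempty and that $B_0(y)=0$ whenever some $y_I=0$. We postpone its proof and first explain how it gives Theorem \ref{thm:main}.

Call a convex function $u$ {\it twice differentiable at $x$}, with Hessian $D^2u(x)=H$, if all $p\in\partial u(x+h)$ satisfy $p=\nabla u(x)+Hh+o(|h|)$. By Alexandrov's theorem, this holds almost everywhere in the interior of $\{u<\infty\}$, and $D^2u$ is the absolutely continuous part of the distributional Hessian. We write $u^*$ for the Legendre transform. The next results are due to Brenier \cite{Brenier} and McCann \cite{Mc95}, \cite[Section 4 and Appendix]{Mc97}.

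\begin{theorem}[Brenier, McCann]\label{thm:BM}
\

a) Let $\rho,G$ be probability densities on $\R^d$. There is a lower semicontinuous convex $u:\R^d\to\R\cup\{\infty\}$ such that $\rho$ vanishes almost everywhere outside the interior $U$ of $\{u<\infty\}$, $\nabla u$ pushes $\rho$ forward to $G$, and $\nabla u^*$ pushes $G$ forward to $\rho$. Moreover, $\rho=G(\nabla u)\det D^2u$ almost everywhere on $\{\rho>0\}$.

b) If $u$ is twice differentiable at $x$ with invertible Hessian $H$, then $u^*$ is twice differentiable at $\nabla u(x)$ with Hessian $H^{-1}$.

c) If $\varphi$ is convex on an open convex set $O\subset\R^k$ and $g\geq0$ is a Borel function, then $\int_Og(\nabla\varphi)\det D^2\varphi\leq\int_{\R^k}g$.
\end{theorem}

Let $\theta(t)=e^t/(1+e^t)$, so that $\theta'$ is a positive probability density on $\R$. Define
\[
\Psi(p)=\sum_i\log(1+e^{v_i\cdot p}),\qquad A(p)=D^2\Psi(p)=\sum_i\theta'(v_i\cdot p)\,v_iv_i^T.
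\]
The matrix $A(p)$ is positive definite. By the Cauchy-Binet formula,
\[
\int_{\R^d}\det A(p)\,dp=\sum_{J\in\I_d}[J]^2\int_{\R^d}\prod_{j\in J}\theta'(v_j\cdot p)\,dp=\sum_{J\in\I_d}[J]=|Z|.
\]
Thus $G=|Z|^{-1}\det A$ is a positive probability density. It will be our target measure.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $F$ be any function with $0\leq F\leq B_0((f_I\circ P_I)_I)$ almost everywhere and $0<\Lambda:=\int F<\infty$. Apply Theorem \ref{thm:BM} with $\rho=F/\Lambda$ and the above $G$. Write $H=D^2u$ and, at almost every $x\in U$, define
\[
q_I(x)=\det\big(v_I^TH(x)v_I\big)\prod_{i\in I}\theta'\big(v_i\cdot\nabla u(x)\big)\geq0.
\]

We first bound the integral of $q_I$ on each fiber of $P_I$. For $z\in K_I^\perp$, the function $\varphi_z(t)=u(z+v_It)$ is convex on the open convex set $\{t\in\R^k:z+v_It\in U\}$. Let $g(\tau)=\prod_{i\in I}\theta'(\tau_i)$, which has integral $1$. For almost every $z$ and $t$, we have $q_I(z+v_It)=g(\nabla\varphi_z(t))\det D^2\varphi_z(t)$. Theorem \ref{thm:BM}c gives
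\begin{equation}\label{eq:fiber}
\int_{\{t\,:\,z+v_It\in U\}}q_I(z+v_It)\,dt\leq1\qquad\text{for almost every }z.
\end{equation}
Since $dx=[I]\,dt\,dz$, it follows that
\begin{equation}\label{eq:upper}
\int_Uf_I(P_Ix)\,q_I(x)\,dx\leq[I]\int f_I.
\end{equation}

Next we bound $\sum_If_I(P_Ix)q_I(x)$ from below. At almost every $x$ with $F(x)>0$, all the numbers $f_I(P_Ix)$ are positive. Put $p=\nabla u(x)$ and
\[
a_i=\theta'(v_i\cdot p)^{1/2}A(p)^{-1/2}v_i,\qquad M=A(p)^{1/2}H(x)A(p)^{1/2}.
\]
Then $\sum_ia_ia_i^T=\Id$ and $q_I(x)=\det(a_I^TMa_I)$. The equation in Theorem \ref{thm:BM}a reads $\det M=|Z|F(x)/\Lambda$. Because $\frac d{d-k}\pi\in\PP$, the definition of $B_0$ gives $\prod_If_I(P_Ix)^{\pi_I}\geq F(x)^{1-k/d}$. Lemma \ref{lemma:det} therefore yields
\begin{equation}\label{eq:lower}
\sum_If_I(P_Ix)\,q_I(x)\geq\binom dk\left(\frac{|Z|}{\Lambda}\right)^{k/d}F(x).
\end{equation}

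Integrating \eqref{eq:lower} over $\{F>0\}$ and using \eqref{eq:upper}, we obtain
\[
\binom dk|Z|^{k/d}\Lambda^{1-k/d}\leq\sum_I[I]\int f_I.
\]
Taking the supremum over $F$ proves \eqref{eq:main}. For \eqref{eq:sets}, let $f_I$ be the indicator function of the shadow of $\Omega$ along $K_I$. By Fubini's theorem, $f_I\circ P_I=1$ almost everywhere on $\Omega$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemma:det}]
Let $N=\binom dk$. For $I\in\I_k$, let $\omega_I$ be the unit vector in the direction of $\bigwedge_{i\in I}a_i$ in $\bigwedge^k\R^d$, and let $\Pi_I$ be the orthogonal projection onto $TK_I$. Taking the $k$-th exterior power of $\sum a_ia_i^T=\Id$ gives
\[
\sum_I\pi_I\,\omega_I\omega_I^T=N^{-1}\Id.
\]
In particular, $\sum_I\pi_I=1$. For a symmetric matrix $S$, define $S^{(k)}$ by $\bigwedge^ke^{tS}=e^{tS^{(k)}}$. Then $\langle S^{(k)}\omega_I,\omega_I\rangle=\tr(S\Pi_I)$ and $\tr S^{(k)}=N\frac kd\tr S$. Hence
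\begin{equation}\label{eq:frame}
\sum_I\pi_I\tr(S\Pi_I)=\frac kd\tr S,\qquad\text{that is,}\qquad\sum_I\pi_I\Pi_I=\frac kd\Id.
\end{equation}

With $s_I=\frac d{d-k}\pi_I$, this says $\sum_Is_I(\Id-\Pi_I)=\Id$. So $s_I\leq1$, and taking traces gives the first condition in \eqref{eq:polytope}. If $W$ is a subspace and $\Pi$ is the orthogonal projection onto $TW$, then
\[
\dim W=\sum_Is_I\tr\big((\Id-\Pi_I)\Pi\big)\leq\sum_Is_I\dim\big((\Id-\Pi_I)TW\big)=\sum_Is_I\dim(P_IW).
\]
Thus $s\in\PP$.

Now write $M=e^S$. Jensen's inequality for the spectral measure of $S^{(k)}$ gives
\[
\det(a_I^TMa_I)=N\pi_I\big\langle e^{S^{(k)}}\omega_I,\omega_I\big\rangle\geq N\pi_I\,e^{\tr(S\Pi_I)}.
\]
Multiply by $y_I$, sum, and apply the arithmetic-geometric mean inequality with weights $\pi_I$. By \eqref{eq:frame}, the result is \eqref{eq:det}.

Equality in Jensen's inequality means that $\omega_I$ is an eigenvector of $\bigwedge^kM$, so that $M$ preserves $TK_I$. By \eqref{eq:lines}, each $a_i$ is then an eigenvector of $M$. Equality in the arithmetic-geometric mean inequality gives the last assertion.
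\end{proof}

\section{Existence of Extremizers and Rearrangement}

\begin{proof}[Proof of Theorem \ref{thm:extremizers}, except for the description of all maximizers]
The restriction of $L_j$ to $v_j^\perp$ has Jacobian $|v_j|$. Therefore $|v_j|\int_{v_j^\perp}f_j\circ L_j=\int f_j$ and, as in \eqref{eq:projvol}, $|L_jZ_w|=\partial_jV(w)$.

Let $w$ maximize $V$ on the simplex $\{w\geq0:w\cdot m=1\}$. Then $V(w)>0$, and there is $\lambda$ such that $\partial_jV(w)\leq\lambda m_j$ for all $j$, with equality when $w_j>0$. Euler's identity gives $\lambda=dV(w)>0$. Since $\partial_jV$ is homogeneous of degree $d-1$, a multiple of $w$ satisfies \eqref{eq:KKT}.

Take any $w'$ with $V(w')>0$, and apply Theorem \ref{thm:main} with $k=1$ to the vectors $w'_jv_j$ for which $w'_j>0$. Discarding maps can only increase $B_0$, because the polytope of a subfamily embeds in $\PP$ by extension by zero. We obtain
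\begin{equation}\label{eq:weights}
d\,V(w')^{1/d}\left(\int B_0(f_1(L_1x),\dots,f_n(L_nx))\,dx\right)^{1-1/d}\leq w'\cdot m.
\end{equation}
If $w$ satisfies \eqref{eq:KKT}, then $w\cdot m=\sum_jw_j\partial_jV(w)=dV(w)$. So \eqref{eq:weights} with $w'=w$ bounds the integral by $V(w)$. On the other hand, if $f_j=1_{E_j}$ with $E_j\supset L_jZ_w$, then the integrand equals $1$ on $Z_w$. The maximum is thus $V(w)$. Applying \eqref{eq:weights} to this maximizer, with $w'$ arbitrary, gives \eqref{eq:value}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:zonoid}]
Let $\mathcal D$ be a finite set of lines which includes the coordinate axes. Apply Theorem \ref{thm:extremizers} to the orthogonal projections along these lines, with masses $\sigma_K(\Omega)\in(0,\infty)$. The indicator functions of the shadows of $\Omega$ are competitors, so $|\Omega|\leq|Z_w|$. After shrinking and translating $Z_w$, we find that the set $\mathcal Z_{\mathcal D}$ of zonoids $Z$ centered at the origin with
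\[
|Z|=|\Omega|,\qquad\sigma_K(Z)\leq\sigma_K(\Omega)\ \text{ for all }K\in\mathcal D
\]
is nonempty.

This set is closed in the Hausdorff metric, and we claim it is bounded. By Cauchy's formula, the surface area of a convex body is at most twice the sum of the measures of its coordinate projections. The inradius is at least the volume divided by the surface area, so it is bounded below on $\mathcal Z_{\mathcal D}$. A convex body with given volume and with inradius bounded below has bounded diameter, which proves the claim.

By Blaschke's selection theorem, the sets $\mathcal Z_{\mathcal D}$ are compact. They have the finite intersection property, so some $Z$ belongs to all of them.
\end{proof}

\begin{remark}
Theorem \ref{thm:zonoid} is particular to hyperplane projections. An octahedron in $\R^3$ is an intersection of four slabs. A centrally symmetric convex body which is no wider in those four directions fits inside a translate of the octahedron. If it has the same volume, it is that translate, which is not a zonoid.
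\end{remark}

\section{Cases of Equality}

The function $\Psi$ is strictly convex and differs from the support function $\sum_i\max(v_i\cdot p,0)$ of $Z$ by a bounded amount. Hence $\nabla\Psi$ is a diffeomorphism of $\R^d$ onto the interior $Z^\circ$ of $Z$. It pushes $G$ forward to the uniform distribution on $Z$.

Suppose that $\Omega$ gives equality in \eqref{eq:sets}. After a dilation, we may assume $|\Omega|=|Z|$. Let $u$ be the function from the proof of Theorem \ref{thm:main}, where $F=1_\Omega$ and $f_I$ is the indicator function of the shadow $E_I$ of $\Omega$ along $K_I$. Since $G$ is positive everywhere, $u^*$ is finite everywhere. The map
\[
Y=\nabla u^*\circ(\nabla\Psi)^{-1}
\]
is defined almost everywhere on $Z$, and it pushes Lebesgue measure on $Z$ forward to Lebesgue measure on $\Omega$. We will show first that $Y$ has derivative $\Id$ almost everywhere. This still allows $Y$ to tear $Z$ into pieces, so we then show that it also preserves the fibers of each $P_I$.

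\begin{lemma}\label{lemma:singular}
There is a Borel set $\Omega'\subset\Omega\cap U$, of full measure in $\Omega$, on which $u$ is twice differentiable with $D^2u=A(\nabla u)^{-1}$. The function $\chi=u^*-\Psi$ is convex, and its distributional Hessian is a singular measure.
\end{lemma}

\begin{proof}
Equality holds in Lemma \ref{lemma:det} at almost every point of $\Omega$, with all $y_I=1$ and $\det M=1$. So $\prod_{i\in I}\mu_i$ does not depend on $I$. Letting $I$ range over the $k$-element subsets of a basis and using $k<d$, we see that the $\mu_i$ agree on that basis. Thus $M=\Id$, which is the first assertion.

By Theorem \ref{thm:BM}b, $D^2u^*=A$ on $\nabla u(\Omega')$, and hence almost everywhere on $\R^d$. The distributional Hessian of $u^*$ is therefore the sum of $A(p)\,dp$ and a positive semidefinite singular measure.
\end{proof}

\begin{lemma}\label{lemma:fibers}
For each $I\in\I_k$, the map $P_IY(y)$ agrees almost everywhere on $Z$ with a function of $P_Iy$.
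\end{lemma}

\begin{proof}
Only the points of $\Omega$ were used in integrating \eqref{eq:lower}. Equality in \eqref{eq:sets}, together with \eqref{eq:fiber}, therefore forces
\begin{equation}\label{eq:full}
\int_{\{t\,:\,z+v_It\in\Omega'\}}g(\nabla\varphi_z)\det D^2\varphi_z\,dt=1
\end{equation}
for almost every $z\in E_I$. Fix such a $z$.

For $\tau\in\R^k$, let $p(\tau)$ minimize $u^*(p)-z\cdot p$ subject to $v_I^Tp=\tau$. The fiber $z+K_I$ contains a point $x_1\in U$, and $u^*(p)-x_1\cdot p\geq\epsilon|p|-C$ for some $\epsilon>0$. So the minimizer exists and is locally bounded in $\tau$. It is unique, since $u^*=\Psi+\chi$ is strictly convex. It is characterized by the existence of $t(\tau)\in\R^k$ with
\begin{equation}\label{eq:optimal}
z+v_It(\tau)\in\partial u^*(p(\tau)),
\end{equation}
and $t(\tau)$ is locally bounded as well. We claim that
\[
\gamma(\tau)=P_I\nabla\Psi(p(\tau))
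\]
is constant.

Since $u^*-\Psi$ is convex, \eqref{eq:optimal} shows that on any bounded set of $\tau,\tau'$,
\[
c\,|p(\tau)-p(\tau')|^2\leq(t(\tau)-t(\tau'))\cdot(\tau-\tau')
\]
for some $c>0$. Thus $p$ is continuous, and the $j$-th component $t_j$ is nondecreasing in $\tau_j$. Take $\tau'=\tau+he_j$ and integrate, first in $\tau_j$. For each cube $Q$ this gives $\int_Q|p(\tau+he_j)-p(\tau)|^2d\tau=O(h^2)$. Hence $p$ and $\gamma$ belong to $W^{1,2}_{\rm loc}$.

Now let $x_0=z+v_It_0\in\Omega'$, and put $p_0=\nabla u(x_0)$ and $\tau_0=v_I^Tp_0=\nabla\varphi_z(t_0)$. Then $p(\tau_0)=p_0$, and $u^*$ is twice differentiable at $p_0$ with Hessian $A(p_0)$. Applying $P_I$ to \eqref{eq:optimal}, we find that $h=p(\tau)-p_0$ satisfies
\[
P_IA(p_0)h=o(|h|),\qquad v_I^Th=\tau-\tau_0
\]
as $\tau\to\tau_0$. The linear map $h\mapsto(P_IA(p_0)h,v_I^Th)$ is injective, because $h\cdot A(p_0)h=0$ on its kernel. So $h=O(|\tau-\tau_0|)$, and $\gamma$ has derivative zero at $\tau_0$.

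Let $\mathcal N$ be the Borel set on which $\gamma$ fails to have derivative zero. We have just seen that $\nabla\varphi_z(t)\notin\mathcal N$ whenever $z+v_It\in\Omega'$. By \eqref{eq:full} and Theorem \ref{thm:BM}c, applied to $g1_{\R^k\setminus\mathcal N}$, we have $\int_{\R^k\setminus\mathcal N}g\geq1$. So $\mathcal N$ is a null set. A continuous Sobolev function with derivative zero almost everywhere is constant, and the claim follows. Call the constant $\gamma_z$.

Take any $y=\nabla\Psi(p)\in Z^\circ$ with $P_Iy=\gamma_z$, and let $\tau=v_I^Tp$. Then $\nabla\Psi(p)-\nabla\Psi(p(\tau))$ lies in $K_I$, while $p-p(\tau)$ lies in $K_I^\perp$. Strict convexity of $\Psi$ gives $p=p(\tau)$. If $Y(y)$ is defined, then $P_IY(y)=z$ by \eqref{eq:optimal}. Thus $P_IY$ is constant on the section $Z^\circ\cap(\gamma_z+K_I)$.

This section contains $\nabla\Psi(\nabla u(x))$ for every $x\in\Omega'$ with $P_Ix=z$. Since $\nabla\Psi\circ\nabla u$ pushes Lebesgue measure on $\Omega$ forward to Lebesgue measure on $Z$, these sections cover almost all of $Z$.
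\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:equality}]
1) Let $\Omega$ and $Y$ be as above. The map $W(y)=Y(y)-y$ equals $\nabla\chi\circ(\nabla\Psi)^{-1}$, so it is locally of bounded variation on $Z^\circ$. By Lemma \ref{lemma:singular} and the chain rule, $DW=R\,\nu$, where $\nu$ is a positive singular measure and $R(y)$ is the product of a positive semidefinite matrix and a positive definite matrix. In particular, the eigenvalues of $R$ are nonnegative.

Lemma \ref{lemma:fibers} shows that $P_I\partial_{v_i}W=0$ whenever $i\in I\in\I_k$. By \eqref{eq:lines}, each $v_i$ is an eigenvector of $R$ at $\nu$-almost every point. So $R$ is scalar on each $V_\alpha$. In linear coordinates adapted to $\bigoplus V_\alpha$, the matrix $DW$ is therefore diagonal, and its diagonal entries in the block $V_\alpha$ all equal one nonnegative singular measure $\lambda_\alpha$. As $Z^\circ$ is the product of the relative interiors of the $Z_\alpha$, the component $W_\alpha$ depends only on $y_\alpha$.

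Suppose $\dim V_\alpha\geq2$. Given any coordinate $a$, choose a coordinate $b\neq a$ in the block $V_\alpha$. Then
\[
\partial_a\lambda_\alpha=\partial_a\partial_bW_b=\partial_b\partial_aW_b=0.
\]
So $\lambda_\alpha$ is a multiple of Lebesgue measure. Being singular, it vanishes, and $Y_\alpha$ is a translation. If instead $\dim V_\alpha=1$, then $W_\alpha$ is nondecreasing, so $Y_\alpha$ does not decrease distances.

In both cases, $Y_\alpha$ pushes Lebesgue measure on $Z_\alpha$ forward to a density $\rho_\alpha\leq1$ of the same mass. Since $1_\Omega(x)=\prod_\alpha\rho_\alpha(x_\alpha)$ almost everywhere, each $\rho_\alpha$ is an indicator function. This is the stated form of $\Omega$.

Conversely, each $K_I$ is a direct sum of subspaces of the $V_\alpha$. In the quotient by $K_I$, the shadow of $\sum\Omega_\alpha$ is the product of the shadows of the factors. A one-dimensional factor is either kept whole or collapsed to a point. Hence $\sigma_I(\sum\Omega_\alpha)=\sigma_I(Z)$ for all $I$, and equality holds.

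2) The stated functions give equality by \eqref{eq:projvol} and homogeneity. For the converse, run the proof of Theorem \ref{thm:main} with $F=B_0((f_I\circ P_I)_I)$. Equality holds in Lemma \ref{lemma:det} almost everywhere on $\{F>0\}$. By irreducibility, $M$ is scalar there, so the numbers $f_I(P_Ix)$ have a common value $\lambda(x)$. Put $\lambda=0$ elsewhere. Then $F=\lambda^{\kappa}$ with $\kappa=\frac d{d-k}$.

The sets $\Omega_t=\{\lambda>t\}$ satisfy $\sigma_I(\Omega_t)\leq|\{f_I>t\}|$. By \eqref{eq:sets} and Minkowski's integral inequality,
\[
\sum_I[I]\int f_I\geq\sum_I[I]\int_0^\infty\sigma_I(\Omega_t)\,dt\geq\binom dk|Z|^{k/d}\int_0^\infty\|1_{\Omega_t}\|_\kappa\,dt\geq\binom dk|Z|^{k/d}\|\lambda\|_\kappa.
\]
All three inequalities must be equalities. Since $\kappa>1$, the last one gives $\lambda=c1_\Omega$ for some set $\Omega$. The middle one and part 1) give $\Omega=x_0+rZ$. The first one then gives $f_I=c1_{P_I\Omega}$.
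\end{proof}

\begin{proof}[Conclusion of the proof of Theorem \ref{thm:extremizers}]
A maximizer gives equality in \eqref{eq:main} for the vectors $w_jv_j$ with $w_j>0$. By Theorem \ref{thm:equality}, $f_j=c1_{L_jZ'}$ for these $j$, where $Z'=x_0+rZ_w$. The mass constraint forces $c=r^{1-d}$.

Such a tuple is a maximizer exactly when $B_0((f_j\circ L_j)_j)=c^{d/(d-1)}$ almost everywhere on $Z'$. This holds if every $f_j\circ L_j$ is at least $c$ there. If some $j$ with $w_j=0$ has $f_j(L_jx)<c$, extend $v_j$ to a basis using vectors $v_i$ with $w_i>0$. The exponent vector equal to $\frac1{d-1}$ on this basis and to $0$ elsewhere lies in $\PP$, so $B_0<c^{d/(d-1)}$ at $x$.
\end{proof}

\section{Examples and Consequences}

\begin{example}
For Young's maps on $\R^2$, we have $B_0(y)=\min(y_1y_2,y_1y_3,y_2y_3)$ and $V(w)=w_1w_2+w_1w_3+w_2w_3$. Suppose that $f,g,h\geq0$ have integrals $\alpha,\beta,\gamma$ which satisfy the strict triangle inequalities. Solving \eqref{eq:KKT} gives $w_1=(\beta+\gamma-\alpha)/2$, and similarly for $w_2,w_3$. With $0/0=0$, Theorem \ref{thm:extremizers} becomes
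\[
\iint\frac{f(y)g(x-y)h(x)}{\max(f(y),g(x-y),h(x))}\,dxdy\leq\frac{2\alpha\beta+2\beta\gamma+2\gamma\alpha-\alpha^2-\beta^2-\gamma^2}4.
\]
Equality holds only for a common multiple of the indicator functions of three intervals with compatible centers. For indicator functions, the left side is \eqref{eq:RS}. We thus recover the one-dimensional Riesz-Sobolev inequality and Burchard's theorem \cite{Burchard} on its cases of equality in this range, with no use of symmetrization.
\end{example}

\begin{example}
Add to the $d$ coordinate projections of Loomis and Whitney the map $L_{d+1}x=(x_1-x_d,\dots,x_{d-1}-x_d)$. Any $d$ of the vectors $v_j$ have determinant $\pm1$. If $|L_j\Omega|\leq1$ for all $j$, then Theorem \ref{thm:extremizers} gives the sharp bound
\[
|\Omega|\leq(d+1)\,d^{-d/(d-1)}.
\]
When $d=3$, this is about $0.770$, and the unique maximizer up to translations and null sets is a rhombic dodecahedron. The sharp Brascamp-Lieb inequality with equal exponents gives only the square root of this number, about $0.877$.
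\end{example}

By Theorem \ref{thm:zonoid}, any upper bound for volume which is monotone in the hyperplane projections and valid for zonoids holds for all bounded measurable sets.\begin{corollary}
Let $Z$ be a zonoid with nonempty interior and let $\Omega$ be measurable. If $\sigma_K(\Omega)\leq\sigma_K(Z)$ for every line $K$ through the origin, then $|\Omega|\leq|Z|$.
\end{corollary}

\begin{proof}
We may assume that $\Omega$ is bounded and has positive measure. Replace it by the zonoid from Theorem \ref{thm:zonoid}. For convex bodies, the statement is the theorem of Petty \cite{Petty} and Schneider \cite{Sch67} on Shephard's problem.
\end{proof}

Lastly, we record a sharp inequality of Gagliardo-Nirenberg type.

\begin{corollary}
In the setting of Theorem \ref{thm:main}, every measurable $\phi:\R^d\to\R$ satisfies
\[
\binom dk|Z|^{k/d}\,\|\phi\|_{L^{d/(d-k)}}\leq\sum_{I\in\I_k}[I]\int_{K_I^\perp}\esssup_{z+K_I}|\phi|\;dz,
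\]
with equality for $\phi=1_Z$.
\end{corollary}

\begin{proof}
We may assume that $\phi$ is bounded. Apply \eqref{eq:main} with $f_I(z)=\esssup_{z+K_I}|\phi|$. Every $s\in\PP$ has $\sum_Is_I=\frac d{d-k}$, so $B_0(y)\geq(\min_Iy_I)^{d/(d-k)}$.
\end{proof}

For $k=1$ and $\phi\in C_c^1$, the supremum of $|\phi|$ on a line is at most half of its variation there. The corollary therefore strengthens the sharp $L^1$ Sobolev inequality for every norm which is the support function of a centered zonotope.

\end{document}
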